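# The circle is not the Poisson boundary: a short proof by time reversal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gilabert Vio, Kravaris and Silva proved that if a countable group acts minimally, proximally and topologically nonfreely on the circle, then the circle is not the Poisson boundary of any nondegenerate random walk of finite entropy. We give a one-page proof, which applies the chain rule for entropy to a stationary point of the reversed walk. It needs no contraction estimates and no proximality. The same argument shows that, for every countable group and every nondegenerate measure of finite entropy, the action on the Poisson boundary is essentially free modulo its kernel.

## 1. Introduction

A probability measure $\mu$ on a countable group $G$ is *nondegenerate* if its support generates $G$ as a semigroup. Its entropy is $H(\mu)=-\sum_g\mu(g)\log\mu(g)$. A probability measure $\nu$ on a $G$-space is *$\mu$-stationary* if $\nu=\sum_g\mu(g)\,g\nu$. An action by homeomorphisms is *minimal* if every orbit is dense. It is *topologically nonfree* if some $a\neq e$ fixes a nonempty open set pointwise.

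**Theorem 1.** *Let $G\le \mathrm{Homeo}_+(S^1)$ be a countable group acting minimally and topologically nonfreely. Let $\mu$ be a nondegenerate probability measure on $G$ with $H(\mu)<\infty$, and let $\nu$ be a $\mu$-stationary probability measure on $S^1$. Then $(S^1,\nu)$ is not the Poisson boundary of $(G,\mu)$.*

If the action is also proximal, then $\nu$ is unique and $(S^1,\nu)$ is a quotient of the Poisson boundary [DKN]. In that case Theorem 1 is the main theorem of Gilabert Vio, Kravaris and Silva [GKS]. For Thompson's group $T$, their theorem answered a question of Deroin [D] and Navas [N].

### Previous proofs

The proof in [GKS, §§3–7] shows that the entropy of the walk, conditioned on its limit point, grows linearly. It develops a conditional version of a method of Erschler [E]. It uses an exponential contraction theorem of I. Choi to find linearly many "dominating" intervals along a trajectory. A combinatorial argument then shows that different choices of increments at the corresponding times give different group elements.

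Two other approaches are known.

- For piecewise affine groups, and measures with a finite expected number of breakpoints, [GKS, §8] constructs an explicit boundary that is not a quotient of the circle, following Kaimanovich [K3]. This separate result does not cover Theorem 1, and we do not reprove it.
- Almost every stabilizer in a Poisson boundary is amenable [Z; AR, Corollary 5.3.33]. As observed in [GKS], nonamenability of Thompson's group $F$ therefore gives the conclusion for $T$, with no entropy assumption. The same holds whenever the point stabilizers contain $F$. A proof that $F$ is nonamenable appeared in September 2026 [O]; see also [KL, J]. This deduction is short, but it rests on the solution of the amenability problem for $F$, which we do not use.

### What is new

Write $\check\mu(g)=\mu(g^{-1})$. We deduce Theorem 1 in a few lines from a statement about arbitrary groups.

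**Proposition 2.** *Let $\mu$ be a nondegenerate probability measure of finite entropy on a countable group $G$. Suppose that the fixed set of $a\in G$ in the Poisson boundary of $(G,\mu)$ has positive measure. Then $a$ preserves every $\check\mu$-stationary probability measure on every standard Borel $G$-space.*

The proof uses basic properties of conditional entropy and the easy direction of Kaimanovich's entropy criterion. That criterion is also used in [GKS], and the appendix recalls the short proof of the direction we need. One inequality, Lemma 4, replaces the arguments of [GKS, §§3–7]. No result of [GKS] and no theorem on random circle dynamics is used.

Proposition 2 also gives the following stronger theorem, which to my knowledge is new.

**Theorem 3.** *Let $\mu$ be a nondegenerate probability measure of finite entropy on a countable group $G$, with Poisson boundary $(X,\nu)$. Then $\nu(\mathrm{Fix}(a))\in\{0,1\}$ for every $a\in G$. Hence almost every stabilizer equals the kernel of the action on $(X,\nu)$. If $G$ has no nontrivial amenable normal subgroup, the action is essentially free.*

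Essential freeness was known for specially constructed measures on groups with infinite conjugacy classes [EK]. It was also known for all nondegenerate measures on groups with no nontrivial finite normal subgroup and no amenable normalish subgroup [CGS]. Finite entropy cannot be dropped from Theorem 3: Alpeev [A] constructed fully supported measures whose boundary stabilizers are not normal.

### The idea and its sources

As in [GKS], we start from the observation that a boundary point fixed by $a$ cannot distinguish an increment $a$ from an increment $e$. We do not try to recover these increments from the position $w_n$ of the walk. Instead we apply $w_n^{-1}$ to an independent point with a $\check\mu$-stationary law. If $a$ does not preserve this law, then each step passes a fixed positive amount of extra information to that point. All of this information must be contained in $w_n$.

Lemma 4 is a relative form of the Kaimanovich–Vershik inequality between Furstenberg entropy and asymptotic entropy [KV], to which it reduces when $X$ is a point. Using $\mu$ and $\check\mu$ together is familiar from Kaimanovich's strip criterion [K2].

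## 2. Standard facts

All $G$-spaces are standard Borel. Let $U,U'$ be discrete random variables of finite entropy, and let $V,W$ be arbitrary random variables. We use the following properties of mean conditional entropy (see [R, §5]).

- **Chain rule.** $H(U,U'\mid V)=H(U\mid V)+H(U'\mid U,V)$.
- **Monotonicity.** If $W$ is a function of $V$, then $H(U\mid V)\le H(U\mid W)$.
- **Equality case.** $H(U\mid V,W)=H(U\mid V)$ if and only if $U$ and $W$ are conditionally independent given $V$. This holds in particular if $W$ is independent of $(U,V)$.

Let $g_1,g_2,\dots$ be independent with law $\mu$, and put $w_n=g_1\cdots g_n$. For a $\mu$-stationary space $(X,\nu)$, define
$$
u_n(\mu,\nu)=H(w_n\mid w_n\xi),\qquad\text{where $\xi$ has law $\nu$ and is independent of $w_n$.}
$$

If $(X,\nu)$ is the Poisson boundary, the limit point of the walk equals $w_n\xi_n$. Here $\xi_n$ is the limit point of the walk with increments $g_{n+1},g_{n+2},\dots$, which has law $\nu$ and is independent of $w_n$. So $u_n$ is the entropy of $w_n$ conditioned on the limit point.

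**Entropy criterion** ([K1, Theorem 2], [K2, Theorem 4.6]; see the appendix). *If $H(\mu)<\infty$ and $(X,\nu)$ is the Poisson boundary of $(G,\mu)$, then $u_n(\mu,\nu)=o(n)$.*

## 3. The proof

**Lemma 4.** *Let $H(\mu)<\infty$. Let $(X,\nu)$ be $\mu$-stationary and let $(Y,\lambda)$ be $\check\mu$-stationary. Take independent $\eta,g,\xi$ with laws $\lambda,\mu,\nu$, and put*
$$
\alpha=H(g\mid \xi,\,g\xi),\qquad \beta=H(g\mid \xi,\,g\xi,\,g^{-1}\eta).
$$
*Then $u_n(\mu,\nu)\ge n(\alpha-\beta)$ for all $n\ge1$.*

*Proof.* Take independent $\eta_0,g_1,\dots,g_n,\xi_n$ with laws $\lambda,\mu,\dots,\mu,\nu$. For $1\le k\le n$, define
$$
\xi_{k-1}=g_k\xi_k,\qquad \eta_k=g_k^{-1}\eta_{k-1}.
$$
Thus $\xi_0=w_n\xi_n$ and $\eta_n=w_n^{-1}\eta_0$. By stationarity, $(\eta_{k-1},g_k,\xi_k)$ has law $\lambda\otimes\mu\otimes\nu$. Hence, for every $k$,
$$
H(g_k\mid\xi_k,\xi_{k-1})=\alpha,\qquad H(g_k\mid \xi_k,\xi_{k-1},\eta_k)=\beta .
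$$
Write $\mathbf g=(g_1,\dots,g_n)$ and $\Xi=(\xi_0,\dots,\xi_n)$.

The variable $R_k=(\xi_n,(g_j)_{j\ne k})$ is independent of $g_k$ and determines $\xi_k$. Given $R_k$ and $\xi_{k-1}$, the law of $g_k$ is therefore $\mu$ conditioned on the set $\{s\in G:s\xi_k=\xi_{k-1}\}$. This law depends only on $(\xi_k,\xi_{k-1})$, so $H(g_k\mid R_k,\xi_{k-1})=\alpha$. The pair $(R_k,\xi_{k-1})$ determines $\Xi$ and $g_{k+1},\dots,g_n$. By the chain rule and monotonicity,
$$
H(\mathbf g\mid\Xi)=\sum_{k=1}^n H(g_k\mid \Xi,g_{k+1},\dots,g_n)\ \ge\ n\alpha. \tag{1}
$$

Next, $\eta_0$ is independent of $(\mathbf g,\Xi)$, and $(w_n,\eta_0)$ determines $\eta_n$. Also $\eta_k=g_{k+1}\cdots g_n\eta_n$. Therefore
$$
\begin{aligned}
H(\mathbf g\mid \Xi,w_n)&=H(\mathbf g\mid\Xi,w_n,\eta_0)\ \le\ H(\mathbf g\mid\Xi,\eta_n)\\
&=\sum_{k=1}^nH(g_k\mid \Xi,\eta_n,g_{k+1},\dots,g_n)\\
&\le\sum_{k=1}^nH(g_k\mid\xi_k,\xi_{k-1},\eta_k)=n\beta .
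\end{aligned}\tag{2}
$$

All these entropies are at most $nH(\mu)<\infty$, and $w_n$ is a function of $\mathbf g$. Subtracting (2) from (1) gives
$$
u_n(\mu,\nu)=H(w_n\mid\xi_0)\ge H(w_n\mid \Xi)=H(\mathbf g\mid\Xi)-H(\mathbf g\mid\Xi,w_n)\ge n(\alpha-\beta).\qquad\blacksquare
$$

**Proof of Proposition 2.** Let $(X,\nu)$ be the Poisson boundary and let $(Y,\lambda)$ be $\check\mu$-stationary. Replacing $\mu$ by $\frac12(\mu+\delta_e)$ does not change the harmonic functions or the Poisson boundary. It also preserves nondegeneracy, finite entropy and the stationarity of $\nu$ and $\lambda$. So we may assume $\mu(e)>0$. Then some convolution power $\theta=\mu^{*m}$ has both $e$ and $a$ in its support.

The measure $\theta$ has finite entropy, $\nu$ is $\theta$-stationary, and $\lambda$ is $\check\theta$-stationary. By the entropy criterion,
$$
u_n(\theta,\nu)=u_{mn}(\mu,\nu)=o(n).
$$
Apply Lemma 4 to $\theta$, so that $g$ now has law $\theta$. Since $\beta\le\alpha$ by monotonicity, we get $\alpha=\beta$. By the equality case, $g$ and $g^{-1}\eta$ are conditionally independent given $(\xi,g\xi)$.

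Fix a Borel set $E\subseteq Y$. Almost surely,
$$
\lambda(gE)=\mathbb P(g^{-1}\eta\in E\mid g,\xi)=\mathbb P(g^{-1}\eta\in E\mid \xi,g\xi)=\varphi(\xi,g\xi)
$$
for some Borel function $\varphi$ on $X\times X$. Since $(g,\xi)$ has law $\theta\otimes\nu$, for $\nu$-almost every $x$ we have
$$
\lambda(aE)=\varphi(x,ax)\qquad\text{and}\qquad\lambda(E)=\varphi(x,x).
$$
As $\nu(\mathrm{Fix}(a))>0$, some such $x$ satisfies $ax=x$. Hence $\lambda(aE)=\lambda(E)$. $\blacksquare$

**Proof of Theorem 1.** Since $S^1$ is compact, it carries a $\check\mu$-stationary probability measure $\lambda$. The support of $\nu$ is mapped into itself by every element of $\operatorname{supp}\mu$, and hence by all of $G$. By minimality, $\nu$ has full support. So does $\lambda$, because $\check\mu$ is also nondegenerate.

Let $a\ne e$ fix an open arc pointwise. Then $\nu(\mathrm{Fix}(a))>0$. Suppose that $(S^1,\nu)$ is the Poisson boundary. By Proposition 2, $a$ preserves $\lambda$.

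Remove a fixed point of $a$ from the circle, so that $a$ becomes an increasing homeomorphism of $(0,1)$. Choose $t$ with $a(t)\ne t$. Since $\lambda((0,t])=\lambda((0,a(t)])$, the open interval between $t$ and $a(t)$ is $\lambda$-null. This contradicts the full support of $\lambda$. $\blacksquare$

## 4. Freeness of the boundary action

This section is not needed for Theorem 1.

**Proof of Theorem 3.** Let $(\check X,\check\nu)$ be the Poisson boundary of $(G,\check\mu)$. Suppose that $\nu(\mathrm{Fix}_X(a))>0$. By stationarity and nondegeneracy, $G$ preserves the measure class of $\nu$. So every conjugate $s^{-1}as$ also has a fixed set of positive measure. Proposition 2 gives $s^{-1}as\check\nu=\check\nu$, that is,
$$
as\check\nu=s\check\nu\qquad\text{for all }s\in G.
$$

The Poisson transform sends $f\in L^\infty(\check X,\check\nu)$ to the harmonic function $s\mapsto\int f\,d(s\check\nu)$, and it is injective [KV]. By the last display, $f$ and $f\circ a$ have the same transform, so $f\circ a=f$ almost everywhere. Taking $f$ to be a Borel injection $\check X\to[0,1]$ shows that $a$ fixes almost every point of $\check X$. We have proved
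$$
\nu(\mathrm{Fix}_X(a))>0\ \Longrightarrow\ \check\nu(\mathrm{Fix}_{\check X}(a))=1 .
$$
The measure $\check\mu$ is also nondegenerate and of finite entropy. The same implication, with $\mu$ and $\check\mu$ exchanged, now gives $\nu(\mathrm{Fix}_X(a))=1$.

Since $G$ is countable, almost every stabilizer equals the normal subgroup $N=\{a:\nu(\mathrm{Fix}(a))=1\}$. Almost every stabilizer in a Poisson boundary is amenable [Z; AR, Corollary 5.3.33]. So $N$ is amenable, which gives the last assertion. $\blacksquare$

It follows that the circle plays no special role in Theorem 1.

**Corollary 5.** *Let a countable group $G$ act faithfully, minimally and topologically nonfreely on a compact metrizable space $K$. Let $\mu$ be nondegenerate with finite entropy, and let $\nu$ be a $\mu$-stationary probability measure on $K$. Then $(K,\nu)$ is not the Poisson boundary of $(G,\mu)$.*

*Proof.* As before, $\nu$ has full support. Let $a\neq e$ fix a nonempty open set pointwise. The complement of $\mathrm{Fix}(a)$ is open, and it is nonempty by faithfulness. Thus $0<\nu(\mathrm{Fix}(a))<1$, which Theorem 3 rules out for a Poisson boundary. $\blacksquare$

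This applies, for example, to Thompson's group $V$ acting on the Cantor set.

## Appendix: the entropy criterion

We recall the classical proof of the direction used above. Let $(X,\nu)$ be the Poisson boundary. Let $\xi_k$ be the limit point of the walk with increments $g_{k+1},g_{k+2},\dots$, so that $\xi_0=w_k\xi_k$. Put $\mathcal T_n=\sigma(w_n,w_{n+1},\dots)$. By the standard description of the Poisson boundary [KV], $\xi_0$ generates the tail $\sigma$-algebra $\bigcap_n\mathcal T_n$ modulo null sets.

Write $u_n=H(w_n\mid\xi_0)$. By independence,
$$
H(w_n\mid g_1,\xi_0)=H(g_2\cdots g_n\mid g_1,\xi_1)=u_{n-1}.
$$
Expanding $H(g_1,w_n\mid\xi_0)$ by the chain rule in both orders gives
$$
u_n-u_{n-1}=H(g_1\mid\xi_0)-H(g_1\mid w_n,\xi_0)\le H(g_1\mid\xi_0)-H(g_1\mid\mathcal T_n).
$$
By reverse martingale convergence and Fatou's lemma, $\liminf_n H(g_1\mid\mathcal T_n)\ge H(g_1\mid\xi_0)$. Hence $\limsup_n(u_n-u_{n-1})\le0$. Since $u_n\ge0$, we get $u_n=o(n)$. $\blacksquare$
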